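\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\lr}{\leftrightarrow}

\title{Anomalous decay of correlations in the three-dimensional critical Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the critical nearest-neighbour Ising model on $\Z^3$ does not
attain the infrared bound: its two-point function is $o(|x|^{-1})$. If the
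two-point function has a scaling limit, we prove that the anomalous dimension
$\eta$ is strictly positive, so the limit is not the Gaussian free field. We
also prove that, except possibly in the extreme case $\eta=1/2$, the limit is
not a Gaussian field of any kind. The proofs combine reflection positivity for
Laplacian sources with estimates on disjoint random current clusters.
\end{abstract}

\section{Introduction and main results}

The critical Ising model in three dimensions is believed to differ from a free
field in two ways. Its two-point function should decay like $|x|^{-1-\eta}$ with
$\eta>0$, and its four-point function should violate Wick's rule at large
distances. The conformal bootstrap predicts $\eta\approx0.036$ \cite{KPSV}. In
this paper we prove that the decay is strictly faster than that of the free
field, and we derive both predictions for scaling limits, with one borderline
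exception in the second. We first describe earlier work and our
method, and then give definitions and statements.

\paragraph{The infrared bound.}
Fr\"ohlich, Simon and Spencer \cite{FSS} proved a bound which, together with the
inequalities of \cite{MMS}, shows that the critical two-point function on $\Z^d$,
$d\geq3$, is at most $C|x|^{2-d}$. The bound is attained in high dimensions
\cite{Sakai}. Duminil-Copin and Panis \cite{DCP} showed that it is attained up to
a constant for all $d\geq5$, and up to a logarithm for $d=4$. For $d=3$ they
showed that $\eta\leq1/2$ if the exponent exists. Aizenman and Duminil-Copin
\cite{ADC} used diagonal reflections to obtain a version of the bound which
compares any two scales. These results allow $\eta=0$ in three dimensions, and we
know of no earlier improvement on the order $|x|^{-1}$. We refer to \cite{DC} for
a survey.

\paragraph{Triviality and non-triviality.}
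Scaling limits of the model are Gaussian for $d\geq5$ \cite{Aiz,Fro} and for
$d=4$ \cite{ADC}. For $d=2$, planarity shows that they are not \cite{Aiz}.
Non-Gaussian behaviour is also known for long-range $\varphi^4$ models just below
their upper critical dimension, where a small parameter is available
\cite{BMS,Slade}. In Aizenman's representation, the deviation from Wick's rule is
the probability that two random currents meet. A dimension count suggests that
they do meet when $d=3$ and $\eta<1/2$. The obstacle is that the clusters whose
moments are known are made of two currents each, and their intersection
probability bounds the deviation only from above. Thus even exact knowledge of
the two-point function does not settle the question by a second moment argument.

\paragraph{Random loop models.}
Quitmann and Taggi \cite{QT} proved that random walk
loop soups have macroscopic loops. They apply reflection positivity to sources
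which are discrete Laplacians, and obtain a Key Inequality for the form
$\sum_{x,y}G(x,y)(\triangle v)_x(\triangle v)_y$ without Gaussian domination.
They then read a four-spin correlation as the weight of two joined paths, and
turn the inequality into a macroscopic connection by moment estimates.
Our Key Inequality for the same form shows
that, if the decay is that of the free field, Laplacian sources become null
vectors and two long paths are almost never joined. Moment estimates show that in
three dimensions this cannot happen.

\subsection{Definitions}

Let $\langle\cdot\rangle$ be the infinite-volume state, with free boundary
conditions, of the nearest-neighbour ferromagnetic Ising model on $\Z^3$ at the
critical inverse temperature $\beta_c$. We set
\begin{align*}
G(x,y)&:=\langle\sigma_x\sigma_y\rangle,\\
u(x,y,z,w)&:=G(x,y)G(z,w)+G(x,z)G(y,w)+G(x,w)G(y,z)
 -\langle\sigma_x\sigma_y\sigma_z\sigma_w\rangle .
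\end{align*}
A set or a function in place of a vertex indicates summation. For example,
$G(A,f)=\sum_{x\in A}\sum_yG(x,y)f(y)$ and $\sigma(f)=\sum_xf(x)\sigma_x$. Let
$\Lambda_R(x):=\{y\in\Z^3:|y-x|_\infty\leq R\}$ and $\Lambda_R:=\Lambda_R(0)$. For
$R\geq1$ put
\[
G_R:=G(0,\lfloor R\rfloor e_1),\qquad \chi_R:=R^3G_R,\qquad \Sigma_R:=R^6G_R,\qquad
g(R):=\frac{u(\Lambda_R,\Lambda_R,\Lambda_R,\Lambda_R)}{\Sigma_R^2}.
\]
We call $g(R)$ the \emph{renormalised coupling}. We say that $G$ is
\emph{regular} if there are $c>0$ and $s\in[1,\frac32)$ such that
\begin{equation}\label{eq:R}
G_R\geq c\,(r/R)^s\,G_r\qquad\text{for all }1\leq r\leq R .
\end{equation}
We say that $G$ \emph{has a scaling limit} if, for every
$x\in\R^3\setminus\{0\}$, the ratio $G(0,\lfloor Lx\rfloor)/G_L$ converges to some
$\Gamma(x)\in(0,\infty)$ as $L\to\infty$. No rotation invariance is assumed. In
this case $\Gamma(tx)=\Gamma(te_1)\Gamma(x)$ for $t>0$. Since $G_L$ is monotone,
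$\Gamma$ is homogeneous, and we write its degree as $-1-\eta$. By the results
quoted above, $0\leq\eta\leq\frac12$.

\subsection{Main results about anomalous decay}

Our first theorem is unconditional.

\begin{theorem}\label{thm:decay}
The critical Ising model on $\Z^3$ satisfies
\[
\lim_{|x|\to\infty}|x|\,\langle\sigma_0\sigma_x\rangle=0 .
\]
\end{theorem}

This would still allow convergence to the free field after a slowly varying
correction of the normalisation. The second theorem rules that out.

\begin{theorem}\label{thm:limit}
Suppose that $G$ has a scaling limit. Then:
\begin{enumerate}
\item[(i)] $\eta>0$.
\item[(ii)] If $\eta\neq\frac12$, then $\limsup_{R\to\infty}g(R)>0$. In
particular, $G_L^{-2}u(\lfloor Lx_1\rfloor,\dots,\lfloor Lx_4\rfloor)$ does not
tend to zero almost everywhere. Hence the scaling limit of the four-point
function, if it exists, violates Wick's rule.
\end{enumerate}
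\end{theorem}

Both theorems rest on the following one, which assumes no convergence.

\begin{theorem}\label{thm:coupling}
If $G$ is regular, then $\limsup_{R\to\infty}g(R)>0$.
\end{theorem}

We do not prove that a scaling limit exists, and we do not obtain a bound
$C|x|^{-1-c}$ without that assumption. We also do not exclude a Gaussian limit
with $\eta=\frac12$.

\paragraph{Paper organisation and proof structure.}
Section \ref{sec:currents} introduces random currents and proves an exponential
moment bound for the effect of deleting a cluster. Section \ref{sec:key} derives
the Key Inequality and shows that free-field decay forces $g(R)\to0$. Sections
\ref{sec:transparent}--\ref{sec:four} are independent of Section \ref{sec:key}
and show that $g(R)\to0$ is impossible for regular $G$. Section
\ref{sec:transparent} bounds correlations from below after a deletion which has
little effect at each scale. Section \ref{sec:poly} shows that, if $g(R)$ tends
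to zero, it does so at a polynomial rate. Section \ref{sec:four} uses this rate
to construct more four-fold branch points than a cluster can contain. Section
\ref{sec:proofs} proves the three theorems.

\section*{Notation}

\begin{center}
\begin{tabular}{ll}
$\triangle$, $\Delta$ & lattice and continuum Laplacians\\
$D$, $D\setminus S$ & a finite ferromagnet, and the same with the vertices of $S$ deleted\\
$G_D$, $u_D$ & the functions $G$ and $u$ of $D$\\
$W_D^{ax}(S)$ & weight of $S$ as the cluster joining the sources $a$ and $x$\\
$\Phi_D$, $\mu^D_a$ & free energy and magnetisation in an imaginary field\\
$\op_D(Q)$ & opacity of $D$ in the box $Q$\\
$\M^{z,w}$ & measure on pairs of clusters, defined in \eqref{eq:M}
\end{tabular}
\end{center}

The letters $c,C$ stand for positive finite constants whose values may change.
They never depend on the scales or on the subsystem, unless this is indicated.

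\section{Random currents and imaginary fields}\label{sec:currents}

This section collects the identities and inequalities used later. A
\emph{system} $D=(V,J)$ is a finite set $V$ with couplings $J_{xy}\geq0$ on its
pairs. We write $\langle\cdot\rangle_D$ for its Ising measure in zero field, and
set $\sigma_x=0$ for $x\notin V$. A \emph{subsystem} has $V\subset\Z^3$ and only
nearest-neighbour couplings, all at most $\beta_c$. A finite set
$\Lambda\subset\Z^3$ is identified with the subsystem in which all these
couplings equal $\beta_c$. By Griffiths' inequalities, $G_D$ increases with $V$
and $J$, and $0\leq G_D\leq G$ for subsystems.

\subsection{Cluster weights}

A current $n$ assigns a non-negative integer to each pair. Its weight is
$\prod_eJ_e^{n_e}/n_e!$, and its sources are its vertices of odd degree. Let
$Z_D$ be the total weight of sourceless currents. Let $\W_D^A$ be $Z_D^{-2}$
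times the product weight on pairs $(n_1,n_2)$ such that $n_1$ has sources $A$ and
$n_2$ has none. Lists of sources are read modulo two. An edge is \emph{open} if
$n_1+n_2>0$ on it, and clusters and connections refer to open edges. The mass of
$\W_D^A$ is $\langle\sigma_A\rangle_D$, and the switching lemma \cite{GHS,Aiz}
gives
\begin{equation}\label{eq:switch}
\langle\sigma_A\sigma_x\sigma_y\rangle_D\langle\sigma_x\sigma_y\rangle_D
=\W_D^A[x\lr y].
\end{equation}
Let $W_D^{ax}(S)$ be the $\W_D^{ax}$-weight of the event that the cluster of $a$
has vertex set $S$. It is zero if $a$ or $x$ is not in $V$. Current weights
factorise across closed edges. Hence, for disjoint sets $S_i\ni a_i,x_i$,
\begin{equation}\label{eq:factor}
W_D^{a_1x_1}(S_1)\,W_{D\setminus S_1}^{a_2x_2}(S_2)\cdots
=\W_D^{a_1x_1a_2x_2\cdots}[\text{the cluster of $a_i$ is $S_i$ for every $i$}].
\end{equation}
In particular the left side does not depend on the order of the clusters. We have
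\begin{gather}
\sum_SW_D^{ax}(S)=G_D(a,x),\qquad
\sum_{S\ni y}W_D^{ax}(S)=G_D(a,y)G_D(y,x),\label{eq:one}\\
\sum_{S\ni y,y'}W_D^{ax}(S)\leq
G_D(y,y')\big(G_D(a,y)G_D(y',x)+G_D(a,y')G_D(y,x)\big).\label{eq:two}
\end{gather}
Here \eqref{eq:one} follows from \eqref{eq:switch}, and \eqref{eq:two} is
\cite[Proposition A.3]{ADC}.

\subsection{Imaginary fields}

Set $\Phi_D(f):=-\log\langle\cos\sigma(f)\rangle_D$ and
$\mu_a^D:=\partial_a\Phi_D$, where $\partial_a=\partial/\partial f(a)$. Near
$f=0$,
\[
\Phi_D(f)=\tfrac12G_D(f,f)+\tfrac1{24}u_D(f,f,f,f)+\cdots .
\]

\begin{lemma}\label{lem:identities}
Wherever $\langle\cos\sigma(f)\rangle_{D\setminus S}>0$ for all $S\subset V$,
\begin{align}
\partial_a\partial_x\Phi_D
&=\sum_SW_D^{ax}(S)\,e^{2(\Phi_D-\Phi_{D\setminus S})},\label{eq:idA}\\
\frac{\partial\Phi_D}{\partial J_{ab}}
&=G_D(a,b)+\mu_a^D\mu_b^D-\partial_a\partial_b\Phi_D,\label{eq:idB}\\
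\frac{\partial\mu^D_z}{\partial J_{ab}}
&=\sum_S\Big(W_D^{az}(S)\,\mu_b^{D\setminus S}+W_D^{bz}(S)\,\mu_a^{D\setminus S}\Big)
e^{2(\Phi_D-\Phi_{D\setminus S})}.\label{eq:idC}
\end{align}
\end{lemma}

\begin{proof}
Represent a real field $h\geq0$ by couplings to a ghost vertex. By
\eqref{eq:switch}, $\partial_a\partial_x\log\langle e^{\sigma(h)}\rangle_D$ is the
$\W^{ax}$-weight, in the enlarged system, of the event that $a$ is not connected
to the ghost. Summing over the cluster of $a$, this weight is
$\sum_SW_D^{ax}(S)\langle e^{\sigma(h)}\rangle^2_{D\setminus S}/
\langle e^{\sigma(h)}\rangle_D^2$.
Analytic continuation to $h=if$ gives \eqref{eq:idA}. Direct differentiation
gives \eqref{eq:idB}. Applying $\partial_b$ to \eqref{eq:idA} yields
\[
\sum_SW_D^{az}(S)\,\mu_b^{D\setminus S}e^{2(\Phi_D-\Phi_{D\setminus S})}
=\mu^D_b\,\partial_a\partial_z\Phi_D-\tfrac12\partial_a\partial_b\partial_z\Phi_D .
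\]
Add the same identity with $a$ and $b$ exchanged. The right side becomes
$\partial_z$ of the right side of \eqref{eq:idB}, which proves \eqref{eq:idC}.
\end{proof}

The quadratic part of \eqref{eq:idA} is Aizenman's formula \cite{Aiz},
\begin{equation}\label{eq:u}
u_D(a,x,z,w)=2\sum_SW_D^{ax}(S)\,(G_D-G_{D\setminus S})(z,w)
\in\big[0,\,2G_D(a,x)G_D(z,w)\big].
\end{equation}
The next statement is due to Shlosman \cite{Shl} for $\Phi_D$, and to Camia,
Jiang and Newman \cite{CJN} for its derivative. It follows quickly from
\eqref{eq:idC}, so we include a proof.

\begin{lemma}\label{lem:signs}
All Taylor coefficients at $f=0$ of $\Phi_D$, of $\partial\Phi_D/\partial J_{ab}$
and of $\Phi_D-\Phi_{D\setminus S}$ are non-negative. In particular $u_D\leq u$
for every subsystem.
\end{lemma}

\begin{proof}
If the couplings which meet $S$ are set to zero, $\Phi_D$ becomes
$\Phi_{D\setminus S}-\sum_{x\in S}\log\cos f(x)$, and $-\log\cos$ has
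non-negative coefficients. So, in any given degree, the claim for
$\partial\Phi_D/\partial J_{ab}$ (for all couplings) implies the claim for
$\Phi_D-\Phi_{D\setminus S}$. Taking $S=V$ gives the claim for $\Phi_D$. Now use
induction on $|V|$, and then on the degree. Since $\mu^{D\setminus S}$ has no
constant term, the terms of degree $2k-1$ on the right of \eqref{eq:idC} involve
$\Phi_D-\Phi_{D\setminus S}$ only up to degree $2k-2$. They are therefore
non-negative, and this is the claim in degree $2k$.
\end{proof}

Call $f:\Z^3\to[0,\infty)$ \emph{admissible} if it has finite support and
$u(f,f,f,f)\leq\frac12$. For example, if $Y$ lies in a box of radius $R$, then
\begin{equation}\label{eq:adm}
f=\lambda\,\Sigma_R^{-1/2}\,\mathbf 1_Y\quad\text{is admissible when}\quad
\lambda^4g(R)\leq\tfrac12 .
\end{equation}

\begin{proposition}\label{prop:exp}
Let $f$ be admissible and let $D$ be a subsystem. Then Lemma
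\ref{lem:identities} applies at $f$, and
\begin{gather}
G_D(a,f)\leq\mu_a^D(f)\leq3G_D(a,f),\qquad
2(\Phi_D-\Phi_{D\setminus S})(f)\geq(G_D-G_{D\setminus S})(f,f),\label{eq:mu}\\
\sum_SW_D^{ax}(S)\,e^{(G_D-G_{D\setminus S})(f,f)}
\leq G_D(a,x)+9\,G_D(a,f)G_D(f,x).\label{eq:exp}
\end{gather}
\end{proposition}

\begin{proof}
The Lee--Yang theorem \cite{LY} and Hadamard factorisation give, as in
\cite{New}, $\langle e^{t\sigma(f)}\rangle_D=\prod_j(1+t^2/t_j^2)$ with $t_j>0$.
Hence $12\sum_jt_j^{-4}=u_D(f,f,f,f)\leq\frac12$, and every $t_j$ exceeds $2$.
The same holds for each $D\setminus S$. So all our functions, evaluated at $tf$,
are analytic in $|t|\leq2$. Lemma \ref{lem:signs} then gives the two lower bounds
in \eqref{eq:mu}, and $\partial\Phi_D/\partial J_{ax}\geq0$ at $f$.

Let $\psi(t):=\langle\sigma_ae^{t\sigma(f)}\rangle_D/\langle e^{t\sigma(f)}\rangle_D
=\sum_{n\text{ odd}}\psi_nt^n$. By the Lee--Yang theorem,
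$1+\psi(t)\tanh h\neq0$ when $t$ and $h$ have positive real parts. Thus, for
$\mathrm{Re}\,t>0$, either $\mathrm{Re}\,\psi(t)\geq0$ or $\psi(t)=-1$. The second
case is excluded by continuity, since $\psi\geq0$ on the positive axis. We now use
Rogosinski's coefficient argument. We have
\[
2^n\psi_n=\frac2\pi\int_{-\pi/2}^{\pi/2}\mathrm{Re}\,\psi(2e^{i\vartheta})
\cos(n\vartheta)\,d\vartheta ,
\]
and $|\cos n\vartheta|\leq n\cos\vartheta$ on this interval for odd $n$. Hence
$|\psi_n|\leq n2^{1-n}\psi_1$, and
$\mu_a^D(f)=|\psi(i)|\leq\frac{20}9G_D(a,f)$.

Finally, \eqref{eq:idB} gives
$\partial_a\partial_x\Phi_D\leq G_D(a,x)+\mu_a^D\mu_x^D$, with equality if $a=x$.
Together with \eqref{eq:idA} and \eqref{eq:mu} this proves \eqref{eq:exp}.
\end{proof}

\subsection{Bounds on the two-point function}

We use four known facts.
\begin{itemize}
\item $G_R$ is non-increasing, and $G_{|x|_1}\leq G(0,x)\leq G_{|x|_\infty}$ for
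$x\neq0$ \cite{MMS}.
\item $G_R\leq C/R$ \cite{FSS,MMS}.
\item $R^{-2}G(0,\Lambda_R)\leq Cr^{-2}G(0,\Lambda_r)$ for $1\leq r\leq R$
\cite[Theorem 5.6]{ADC}.
\item $\langle\sigma(f)^{2k}\rangle\leq(2k-1)!!\,G(f,f)^k$ for $f\geq0$ (the
Gaussian inequality \cite{New}).
\end{itemize}
If $G$ is regular, the first fact shows that $G(0,x)$ is comparable to
$G_{|x|\vee1}$. Summing, $G(0,\Lambda_R)$ is comparable to $\chi_R$. With the
third fact we obtain, for $1\leq r\leq R$,
\begin{equation}\label{eq:reg}
c\Big(\frac rR\Big)^s\leq\frac{G_R}{G_r}\leq C\frac rR,\qquad
G(x,y)\geq cG_{|x-y|\vee1},\qquad
G(y,\Lambda_R(x))\leq CR^3G_{|x-y|\vee R}\leq C\chi_R .
\end{equation}
We use these bounds without further mention.

\section{Reflection positivity and the Key Inequality}\label{sec:key}

This section shows that free-field decay of $G$ implies Wick's rule. Let $\Theta$
be the reflection in a plane $x_i=t$ with $t\in\frac12\Z$, or in the plane
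$x_1=x_2$. The state is invariant under all lattice symmetries, and
$\langle X\,\Theta X\rangle\geq0$ for every real local function $X$ of the spins
in a closed half-space bounded by that plane \cite{FILS,ADC}. Define
\[
H(x):=\langle(\triangle\sigma)_0(\triangle\sigma)_x\rangle=\triangle^2G(0,\cdot)(x),
\qquad F(\rho):=\sum_{x\in\Z^3}H(x)\rho^{|x|^2}\quad(0<\rho<1).
\]

\begin{theorem}[Key Inequality]\label{thm:key}
For $0<\rho<1$,
\[
\rho^2F''(\rho)\geq6\sum_{n\geq2}n^2(n^2-1)\rho^{n^2}
\sup_{z'\in\Z^2}\Big|\sum_{z\in\Z^2}H(n,z)\rho^{|z-z'|^2}\Big| .
\]
In particular $F$ is convex.
\end{theorem}

\begin{proof}
By symmetry,
\[
\rho^2F''(\rho)=\sum_xH(x)(|x|^4-|x|^2)\rho^{|x|^2}
=3\sum_xH(x)\,x_1^2(x_1^2-1)\rho^{|x|^2}+6\sum_xH(x)\,x_1^2x_2^2\,\rho^{|x|^2}.
\]
For $n\geq2$, the variables $(\triangle\sigma)_{(n,z)}$ depend only on spins with
$x_1\geq n/2$. Reflection in $x_1=n/2$ shows that $z\mapsto H(n,z)$ is positive
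definite. So is its convolution with the positive definite function
$\rho^{|z|^2}$. This convolution is therefore non-negative at $0$, and largest
there in absolute value. Hence the first sum, with its factor $3$, equals the
right side of the theorem.

For $m\geq1$, the variables $(\triangle\sigma)_{(m,0,k)}$ depend only on spins
with $x_1\geq x_2$. Reflection in $x_1=x_2$ shows that
$k\mapsto\sum_{m,m'\geq1}c_mc_{m'}H(m,m',k)$ is positive definite on $\Z$ for every
real summable sequence $(c_m)$. Take $c_m=m^2\rho^{m^2}$ and sum against
$\rho^{k^2}$. The result is non-negative, and it is one quarter of the second sum.
\end{proof}

Given $b_L>0$, let $\nu_L:=b_L^{-1}L^{-3}\sum_xG(0,x)\delta_{x/L}$. We take either
$b_L=1/L$, or, when $G$ is regular, $b_L=G_L$. In both cases
$G(0,x)\leq Cb_L(t^{-1}+t^{-2})$ with $t=(1+|x|)/L$. So the measures $\nu_L$ have
subsequential vague limits, all of the form $\Gamma(x)dx$. Along such a
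subsequence, summation by parts gives
\begin{equation}\label{eq:conv}
Lb_L^{-1}\sum_xH(x)\psi_L(x/L)\longrightarrow\int\Gamma\,\Delta^2\psi
\end{equation}
whenever $\psi_L\to\psi$ in the Schwartz space.

\begin{proposition}\label{prop:rigid}
Suppose that such a limit satisfies $\Gamma(x)\leq C/|x|$ and
$\int\Gamma\,\Delta^2e^{-y|x|^2}dx=Ay$ for all $y>0$. Then
$\Gamma(x)=A/(24\pi|x|)$ almost everywhere.
\end{proposition}

\begin{proof}
Two derivatives at $y=1$ give $\int\Gamma\,\Delta^2(|x|^4e^{-|x|^2})dx=0$. By
\eqref{eq:conv}, the left side of the Key Inequality at $\rho=e^{-1/L^2}$ is then
$o(b_LL^3)$. Let $\varphi\in C_c^\infty(0,\infty)$ and $\zeta\in\R^2$. The Key
Inequality implies
\[
\sum_{n,z}H(n,z)\,\varphi(n/L)\,e^{-|z-\lfloor L\zeta\rfloor|^2/L^2}=o(b_L/L).
\]
By \eqref{eq:conv}, the distribution $\Delta^2\Gamma$ vanishes on
$\varphi(x_1)e^{-|(x_2,x_3)-\zeta|^2}$ for every $\zeta$. Convolution with a
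Gaussian is injective on tempered distributions, so $\Delta^2\Gamma=0$ on
$\{x_1>0\}$. By symmetry it is supported at the origin, and so equals
$P(\partial)\delta_0$ for a polynomial $P$.

For a test function $\psi$, the bound on $\Gamma$ gives
$|\int\Gamma\,\Delta^2[\psi(\cdot/t)]|\leq C_\psi t^{-2}$ for all $t>0$. Hence $P$
is homogeneous of degree two. By cubic symmetry $P(\partial)$ is a multiple of
$\Delta$. Thus $\Gamma-a/|x|$ is biharmonic on $\R^3$ for some $a$. It is
tempered, hence a polynomial, and it tends to zero at infinity, hence vanishes.
Finally $\int|x|^{-1}\Delta^2e^{-|x|^2}dx=24\pi$.
\end{proof}

The next result is a lattice counterpart of the Jost--Schroer theorem for
massless fields \cite{Poh}. We replace Lorentz invariance by the positivity of
$u$ and Harnack's inequality.

\begin{proposition}\label{prop:wick}
Suppose that $G$ is regular, that $b_L$ is comparable to $G_L$, and that
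$\nu_L\to a|x|^{-1}dx$ as $L\to\infty$. Then $g(L)\to0$.
\end{proposition}

\begin{proof}
By \eqref{eq:u}, the measures
$b_L^{-2}L^{-12}\sum u(x_1,\dots,x_4)\delta_{(x_1,\dots,x_4)/L}$ are locally
bounded. Any subsequential limit has a symmetric density $U$ with
\begin{equation}\label{eq:Ubound}
0\leq U(p_1,p_2,p_3,p_4)\leq C|p_1-p_2|^{-1}|p_3-p_4|^{-1}.
\end{equation}
We must show that $U=0$. Let $\varphi$ be a smooth radial probability density
supported in the ball of radius $\varepsilon$. Let $U_\varepsilon$ be $U$
convolved with $\varphi$ in each variable. It also satisfies \eqref{eq:Ubound}.

We claim that $U_\varepsilon$ is harmonic in $p_1$ at $\ell^\infty$-distance more
than $2\varepsilon$ from the smallest axis-parallel box containing $p_2,p_3,p_4$.
Put $f_i(x)=b_L^{-1/2}L^{-3}\varphi(p_i-x/L)$ for $i=2,3,4$, and define $f_1$ in
the same way with $\Delta\varphi$ in place of $\varphi$. Then
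$\Delta_{p_1}U_\varepsilon$ is the limit of
$u(f_1,\dots,f_4)=\langle\sigma(f_1)Y\rangle$. Here $Y$ is a cubic polynomial in
$\sigma(f_2),\sigma(f_3),\sigma(f_4)$, and $\langle Y^2\rangle$ stays bounded by
the Gaussian inequality. A coordinate plane separates the support of $f_1$ from
the other three supports. Reflection positivity gives
\[
\langle\sigma(f_1)Y\rangle^2\leq
\langle\sigma(f_1)\,\Theta\sigma(f_1)\rangle\,\langle Y\,\Theta Y\rangle
\leq\langle\sigma(f_1)\,\Theta\sigma(f_1)\rangle\,\langle Y^2\rangle .
\]
The first factor converges to the integral of $a/|x-y|$ against two translates of
$\Delta\varphi$ with disjoint supports. This integral is zero, and the claim
follows.

Now fix $p_1,\dots,p_4$ with strictly increasing first coordinates. The
complement of a box is connected. So Harnack's inequality, first in the fourth
variable and then in the third, gives for small $\varepsilon$
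\[
U_\varepsilon(p_1,p_2,p_3,p_4)\leq C_p\,U_\varepsilon(p_1,p_2,p_3,p_1-e_1)
\leq C_p^2\,U_\varepsilon(p_1,p_2,p_1-2e_1,p_1-e_1),
\]
with $C_p$ independent of $\varepsilon$. Consider the last term as a function of
$p_2$. By \eqref{eq:Ubound} and symmetry, it is bounded uniformly in
$\varepsilon$ and vanishes at infinity. It is harmonic outside the
$2\varepsilon$-neighbourhood of the segment $[p_1-2e_1,p_1]$. It is thus at most a
constant times the probability that Brownian motion from $p_2$ hits this
neighbourhood. Segments in $\R^3$ are polar, so this probability tends to zero
with $\varepsilon$. Hence $U=0$ almost everywhere.
\end{proof}

\section{Lower bounds in transparent subsystems}\label{sec:transparent}

Throughout Sections \ref{sec:transparent}--\ref{sec:four} we assume that $G$ is
regular. Define the \emph{opacity} of a subsystem $D$ in a box $Q$ of radius $R$
by
\[
\op_D(Q):=\Sigma_R^{-1}(G-G_D)(Q,Q).
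\]
We show that, if the opacity is small in a sequence of concentric boxes, then
$G_D$ loses only a small power of the distance. All statements hold for any
common centre of the boxes.

\begin{lemma}\label{lem:glue}
For every subsystem $D$ and all non-empty finite sets $A,A',Y$,
\[
G_D(A,A')\geq\frac{|Y|^2}{2G(Y,Y)}\;\min_{y\in Y}G_D(A,y)\;\min_{y\in Y}G_D(y,A').
\]
\end{lemma}

\begin{proof}
We may assume that the two minima, $h$ and $h'$, are positive. The measure
$\sum_{a\in A,x\in A'}W_D^{ax}$ has mass $G_D(A,A')$. Let
$N(S):=\sum_{y\in S\cap Y}(G_D(A,y)G_D(y,A'))^{-1}$. Its integral is $|Y|$ by
\eqref{eq:one}, and the integral of $N^2$ is at most $2G(Y,Y)/(hh')$ by
\eqref{eq:two}. Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:spread}
There is $c_1>0$ with the following property. Let $1\leq r\leq R$ and
$0<\varepsilon\leq\frac12$, and let $\op_D(\Lambda_R)\leq c_1\varepsilon(r/R)^3$. If
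$G_D(A,\cdot)\geq h$ on at least $\varepsilon|\Lambda_r|$ sites of $\Lambda_r$, then
$G_D(A,\cdot)\geq c_1\varepsilon hG_R/G_r$ on at least $\frac34|\Lambda_R|$ sites of
$\Lambda_R$.
\end{lemma}

\begin{proof}
Let $Y\subset\Lambda_r$ be the given set of sites. Call $(y,z)\in\Lambda_R^2$ bad
if $G_D(y,z)<\frac12G(y,z)$. There are at most $C\op_D(\Lambda_R)R^6$ bad pairs. So
the number of $z$ which form a bad pair with more than half of $Y$ is at most
$C\op_D(\Lambda_R)R^6/|Y|$. This is at most $\frac14|\Lambda_R|$ if $c_1$ is small.
For any other $z$, apply Lemma \ref{lem:glue} with $A'=\{z\}$ and with the set
$Y'$ of those $y\in Y$ for which $(y,z)$ is not bad. Since
$G(Y',Y')\leq C|Y'|\chi_r$, we get
$G_D(A,z)\geq c|Y'|hG_R/\chi_r\geq c\varepsilon hG_R/G_r$.
\end{proof}

\begin{proposition}\label{prop:chain}
For every $\theta>0$ there are an integer $M\geq2$ and $\tau_0>0$ with the
following property. Let $L=rM^n$ with $n\geq1$, and suppose that
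$\op_D(\Lambda_{rM^j})\leq\tau_0$ for $1\leq j\leq n$. If $G_D(A,\cdot)\geq h$ on at
least half of $\Lambda_r$, then
\[
G_D(A,\Lambda_L)\geq\frac h{G_r}\Big(\frac rL\Big)^\theta\chi_L .
\]
\end{proposition}

\begin{proof}
Choose $M$ with $M^{-\theta}\leq c_1/2$, put $\tau_0=c_1M^{-3}/2$, and apply Lemma
\ref{lem:spread} $n$ times with $\varepsilon=\frac12$.
\end{proof}

\section{Polynomial decay of a vanishing coupling}\label{sec:poly}

The goal of this section is the following statement.

\begin{proposition}\label{prop:poly}
If $G$ is regular and $g(R)\to0$, then $g(R)\leq CR^{-1/16}$.
\end{proposition}

Deleting a long cluster lowers correlations near each of its points, by a
fraction of order at least $g(\ell)$ at scale $\ell$. We show that these local
losses add up at a much larger scale, where the total loss cannot exceed one.

\subsection{A measure on pairs of clusters}

Fix a finite box $\Lambda$ and a set $T\subset\Lambda$, and write
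$K_T:=G_\Lambda-G_{\Lambda\setminus T}$. For $0\leq t\leq\beta_c$, let $D_t$ be
$\Lambda$ with coupling $t$ on the edges which meet $T$. Define
\begin{equation}\label{eq:M}
\M^{z,w}[X]:=\int_0^{\beta_c}dt\sum_{(a,b)}\sum_{S_1,S_2}
W^{az}_{D_t}(S_1)\,W^{bw}_{D_t\setminus S_1}(S_2)\,X ,
\end{equation}
where $(a,b)$ runs over both orientations of these edges. For sets $Z,Z'$ let
$\M^{Z,Z'}:=\sum_{z\in Z,w\in Z'}\M^{z,w}$; the integrand may then depend on $z$
and $w$. Write $G^{(i)}:=G_{D_t\setminus S_i}$.

By \eqref{eq:factor}, the measure is symmetric under the exchange of $(z,S_1)$
and $(w,S_2)$. So \eqref{eq:one} and \eqref{eq:two} can be applied to either
cluster while the other is held fixed. If $X\geq0$ depends only on $t$ and $S_1$,
they give
\begin{align}
\M^{z,x}[X\mathbf 1_{w\in S_2}]&=\M^{z,w}[X\,G^{(1)}(w,x)],\label{eq:Mone}\\
\M^{z,x}[X\mathbf 1_{w,w'\in S_2}]&\leq
G(w,w')\big(\M^{z,w}[X]\,G(w',x)+\M^{z,w'}[X]\,G(w,x)\big).\label{eq:Mtwo}
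\end{align}

\begin{lemma}\label{lem:M}
The following hold.
\begin{enumerate}
\item[(a)] $\M^{z,w}[1]=K_T(z,w)\mathbf 1_{z\neq w}$.
\item[(b)] $\M^{z,w}[G_\Lambda(w,y)-G^{(1)}(w,y)]\leq2G(z,w)K_T(w,y)$.
\item[(c)] For admissible $f$,
$\sum_wf(w)\,\M^{z,w}\big[e^{(G_{D_t}-G^{(1)})(f,f)}\big]\leq3G(z,f)$.
\item[(d)] If $\ell\leq L$ and $G_\Lambda\geq G/2$ on $\Lambda_L^2$, then
$\chi_L\,\M^{\Lambda_\ell,\Lambda_\ell}[1]\leq C\chi_\ell\,K_T(\Lambda_\ell,\Lambda_L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the linear part of \eqref{eq:idC}, the integrand of \eqref{eq:M} with
$X=1$ is $\frac d{dt}G_{D_t}(z,w)$.

(b) Work in $D_t$, and let $\partial$ be the derivative in $J_{ab}$. By
\eqref{eq:switch},
\begin{align*}
\partial G_{D_t}(z,w)\,G_{D_t}(w,y)-G_{D_t}(z,w)\,\partial G_{D_t}(w,y)
&=\W^{zyab}[w\lr y]-\W^{zyab}[w\lr z]\\
&\leq\W^{zyab}[w\lr y,\ y\not\lr z].
\end{align*}
On the last event, the clusters of $z$ and $y$ each contain one of $a,b$. Sum
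over the edges and integrate over $t$. By \eqref{eq:factor} and \eqref{eq:Mone},
the right side becomes $\M^{z,y}[w\in S_2]=\M^{z,w}[G^{(1)}(w,y)]$. Therefore
\[
\M^{z,w}\big[(G_{D_t}-G^{(1)})(w,y)\big]
\leq\int_0^{\beta_c}G_{D_t}(z,w)\,\frac d{dt}G_{D_t}(w,y)\,dt\leq G(z,w)K_T(w,y).
\]
Since $G_\Lambda-G_{D_t}\leq K_T$ and $\M^{z,w}[1]\leq G(z,w)$, (b) follows.

(c) By \eqref{eq:mu} and \eqref{eq:idC}, the left side is at most
$\int_0^{\beta_c}\frac d{dt}\mu_z^{D_t}(f)\,dt\leq\mu_z^\Lambda(f)\leq3G(z,f)$.

(d) Write $m=\M^{\Lambda_\ell,\Lambda_\ell}[1]$ and $k=K_T(\Lambda_\ell,\Lambda_L)$.
Sum (b) over $z,w\in\Lambda_\ell$ and $y\in\Lambda_L$. With \eqref{eq:Mone} this
gives
\[
c\chi_Lm\leq\M^{\Lambda_\ell,\Lambda_L}\big[|S_2\cap\Lambda_\ell|\big]+C\chi_\ell k .
\]
By \eqref{eq:Mtwo},
$\M^{\Lambda_\ell,\Lambda_L}[|S_2\cap\Lambda_\ell|^2]\leq Cm\chi_\ell\chi_L$. So the
first term on the right is at most $C(\chi_\ell k\cdot\chi_Lm)^{1/2}$, and (d)
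follows.
\end{proof}

\subsection{Squaring the coupling}

\begin{lemma}\label{lem:square}
There is $\gamma_0>0$ with the following property. Let $\gamma\leq\gamma_0$, let
$r_0\geq1$ be an integer, and suppose that $g(R)\leq\gamma$ for all $R\geq r_0$.
Then $g(\ell)\leq\gamma^2$ for all $\ell\geq\gamma^{-8}r_0$.
\end{lemma}

\begin{proof}
Put $p=5/(\frac32-s)$ and $\theta=1/(2p+16)$, and take $M,\tau_0$ from Proposition
\ref{prop:chain}. Constants may depend on these numbers but not on $\gamma$, which
we take small. Suppose that $\ell\geq\gamma^{-8}r_0$ and $g(\ell)>\gamma^2$. Let
$r=\lfloor\gamma^8\ell\rfloor\geq r_0$, and let $L$ be the smallest number of the
form $rM^n$ with $L\geq\gamma^{-p}\ell$. Then $L/r\leq C\gamma^{-p-8}$, so
$(r/L)^\theta\geq c\gamma^{1/2}$. Also
$1/\chi_\ell\leq C\ell^{-3/2}\leq C\gamma^{12}$.

Let $\mathcal Q$ be the family of boxes $\Lambda_{2R}(q)$ with $R=rM^j$,
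$1\leq j\leq n$, and $q\in R\Z^3\cap\Lambda_{3L}$. For such a box $Q$ write
$\tau_Q:=\tau_0\Sigma_R/3$. The size of $\mathcal Q$ is at most a fixed power of
$1/\gamma$. Choose $\Lambda$ so large that $G_\Lambda\geq G/2$ and $u_\Lambda\geq u/2$
for arguments in $\Lambda_{5L}$, and that $(G-G_\Lambda)(Q,Q)\leq\tau_Q$ for all
$Q\in\mathcal Q$.

Set $\B=\Lambda_{3L}$. We take $T$ to be a cluster with sources in $\B$ and with a
marked vertex $v$:
\[
\E[X]:=\frac1{L^3\chi_L^2}\sum_{x,y\in\B}\sum_TW_\Lambda^{xy}(T)
\sum_{v\in T\cap\Lambda_L}X(T,v).
\]
By \eqref{eq:one}, $\E[1]\leq C$. With $B=\Lambda_{2\ell}(v)$, define three measures
and three variables:
\begin{gather*}
\sP_0:=\frac{\E\,\M^{B,B}}{\ell^3\chi_\ell},\qquad
\sP_1:=\frac{\E\,\M^{\B,B}}{\ell^3\chi_L},\qquad
\sP_2:=\frac{\chi_\ell\,\E\,\M^{\B,\B}}{\ell^3\chi_L^2},\\
X_i=X_i(v):=\frac{|S_i\cap B|}{\chi_\ell}\quad(i=1,2),\qquad
\Xi:=\frac{G^{(1)}(w,\B)}{\chi_L}.
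\end{gather*}
By \eqref{eq:Mone}, \eqref{eq:Mtwo} and the symmetry of $\M$,
\begin{equation}\label{eq:transfer}
\sP_1[X_1]=\sP_0[\Xi],\qquad\sP_2[X_1X_2]=\sP_1[X_1\Xi],\qquad\sP_1[X_1^2]\leq C .
\end{equation}
We derive incompatible lower and upper bounds on $\sP_2[X_1X_2]$.

\emph{Step 1: $\sP_0[1]\geq c\gamma^2$.}
By Lemma \ref{lem:M}(a), $\M^{\Lambda_\ell,\Lambda_\ell}[1]\geq
K_T(\Lambda_\ell,\Lambda_\ell)-|\Lambda_\ell|$. Integrate Lemma \ref{lem:M}(d) in
$T$ against $\sum_{z,w\in\Lambda_\ell}W_\Lambda^{zw}$ and use \eqref{eq:u}. This gives
\[
\frac{\chi_\ell}{\chi_L}\,u(\Lambda_\ell,\Lambda_\ell,\Lambda_\ell,\Lambda_L)
\geq\Sigma_\ell^2\Big(cg(\ell)-\frac C{\chi_\ell}\Big)\geq c\gamma^2\Sigma_\ell^2 .
\]
By translation invariance it follows that
\begin{equation}\label{eq:signal}
u(B,B,v,\B)\geq c\gamma^2\Sigma_\ell\chi_L\qquad\text{for every }v\in\Lambda_L .
\end{equation}
Next, exchanging the order of two clusters by \eqref{eq:factor} and using
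\eqref{eq:one},
\begin{equation}\label{eq:exchange}
\sum_{T\ni v}W_\Lambda^{xy}(T)K_T(z,w)=\sum_SW_\Lambda^{zw}(S)
\big(G_\Lambda(x,v)G_\Lambda(v,y)-G_{\Lambda\setminus S}(x,v)G_{\Lambda\setminus S}(v,y)\big).
\end{equation}
By \eqref{eq:u}, this is at least $\frac12u_\Lambda(z,w,v,x)G_\Lambda(v,y)$. With
\eqref{eq:signal} we get $\E[K_T(B,B)]\geq c\gamma^2\Sigma_\ell$. The terms $z=w$
contribute at most $C\ell^3=C\Sigma_\ell/\chi_\ell$, so Step 1 follows from Lemma
\ref{lem:M}(a).

\emph{Step 2: $\sP_i[\Xi<\gamma]\leq C\gamma^8$ for $i=0,1$.}
For a small constant $c_2$, consider the events
\begin{enumerate}
\item[($E_1$)] $(G_\Lambda-G^{(1)})(w,\Lambda_r(w))>c_2\chi_r$;
\item[($E_2$)] $K_T(Q,Q)>\tau_Q$ for some $Q\in\mathcal Q$;
\item[($E_3$)] $(G_{D_t}-G^{(1)})(Q,Q)>\tau_Q$ for some $Q\in\mathcal Q$ containing $w$.
\end{enumerate}
Off $E_1$ we have $G^{(1)}(w,\cdot)\geq cG_r$ on at least half of $\Lambda_r(w)$. Each
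box $\Lambda_R(w)$ with $R=rM^j$, $1\leq j\leq n$, lies in a member of $\mathcal Q$
of radius $2R$. So, off $E_2\cup E_3$, the opacity of $D_t\setminus S_1$ in these
boxes is at most $\tau_0$. If none of the three events occurs, Proposition
\ref{prop:chain} therefore gives $\Xi\geq c\gamma^{1/2}\geq\gamma$. It remains to
bound the weights of the three events.

By \eqref{eq:u}, the quantity \eqref{eq:exchange} is at most
\[
\tfrac12u(z,w,v,x)G(v,y)+\tfrac12u(z,w,v,y)G(v,x)
\leq G(z,v)\big(G(w,x)G(v,y)+G(w,y)G(v,x)\big).
\]
Hence $\E[\sum_{w\in B}K_T(w,\Lambda_r(w))]\leq Cr^3\chi_\ell$. Lemma \ref{lem:M}(b)
and Markov's inequality give
\[
\sP_i[E_1]\leq\frac{Cr^3\chi_\ell}{\ell^3\chi_r}=C\frac{G_\ell}{G_r}\leq C\gamma^8 .
\]
For $Q\in\mathcal Q$ of radius $2R$, the function
$f=(2\gamma)^{-1/4}\Sigma_{2R}^{-1/2}\mathbf 1_Q$ is admissible by \eqref{eq:adm}.
Use \eqref{eq:exp} and $G(\B,f)^2\leq G(\B,\B)G(f,f)$, and sum over $Q$. This gives
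\[
\sum_{x,y\in\B}\sum_TW^{xy}_\Lambda(T)\mathbf 1_{E_2}
\leq\gamma^{-C}e^{-c/\sqrt\gamma}\,L^3\chi_L .
\]
By \eqref{eq:two}, $\sum_{x,y\in\B}\sum_TW_\Lambda^{xy}(T)|T\cap\Lambda_L|^2\leq
CL^3\chi_L^3$. The Cauchy--Schwarz inequality then yields
$\sP_i[E_2]\leq C\,\E[\mathbf 1_{E_2}]\leq\gamma^{-C}e^{-c/\sqrt\gamma}$. Finally,
Lemma \ref{lem:M}(c) with the same $f$ gives
\[
\M^{\B,Q}\big[(G_{D_t}-G^{(1)})(Q,Q)>\tau_Q\big]\leq3G(\B,Q)\,e^{-c/\sqrt\gamma}.
\]
Since $B\subset\B$ and $G(\B,Q)\leq\gamma^{-C}\ell^3\chi_\ell$, summing over $Q$ gives
$\sP_i[E_3]\leq\gamma^{-C}e^{-c/\sqrt\gamma}$. This proves Step 2.

\emph{Step 3: the lower bound.}
By \eqref{eq:transfer} and the first two steps,
$\sP_1[X_1]\geq\gamma(c\gamma^2-C\gamma^8)\geq c\gamma^3$. Therefore
\begin{equation}\label{eq:lower}
\sP_2[X_1X_2]\geq\gamma\Big(\sP_1[X_1]-\sP_1[X_1^2]^{1/2}\,\sP_1[\Xi<\gamma]^{1/2}\Big)
\geq c\gamma^4 .
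\end{equation}

\emph{Step 4: the upper bound.}
Let $\sQ:=\sum_{x,y\in\B}\sum_TW_\Lambda^{xy}(T)\,\M^{\B,\B}$ and
$N:=\sum_{v\in T\cap\Lambda_L}X_1(v)X_2(v)$. Then
\[
\sP_2[X_1X_2]=\frac{\chi_\ell}{\ell^3L^3\chi_L^4}\,\sQ[N],\qquad
\sQ[1]\leq CL^6\chi_L^2 .
\]
Let $v,v'\in\Lambda_L$ and $\varrho=|v-v'|\vee\ell$. Apply \eqref{eq:Mtwo} to $S_2$,
and then to $S_1$. Each application produces a factor $C\ell^3G_\varrho\chi_L$ and
moves one source into $\Lambda_{2\ell}(v)$ or $\Lambda_{2\ell}(v')$. The remaining
mass is at most $C\ell^3\chi_\ell$. So, for every $T$,
\[
\M^{\B,\B}\big[X_1(v)X_1(v')X_2(v)X_2(v')\big]
\leq C\,\frac{\ell^3\chi_L^2}{\chi_\ell}\Big(\frac{G_\varrho}{G_\ell}\Big)^2 .
\]
By \eqref{eq:two}, the clusters $T$ containing $v$ and $v'$ have total weight at
most $C\chi_L^2G(v,v')$. Since $G_\varrho\leq CG_\ell\,\ell/\varrho$, we have
$\sum_{v'}G(v,v')(G_\varrho/G_\ell)^2\leq C\chi_\ell\log(L/\ell)$. Hence
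$\sQ[N^2]\leq C\ell^3L^3\chi_L^4\log(L/\ell)$. By the Cauchy--Schwarz inequality and
\eqref{eq:R},
\[
\sP_2[X_1X_2]\leq C\,\frac{\chi_\ell}{\chi_L}\Big(\frac L\ell\Big)^{3/2}\sqrt{\log\frac L\ell}
\leq C\Big(\frac L\ell\Big)^{s-3/2}\sqrt{\log\frac L\ell}
\leq C\gamma^5\sqrt{\log(1/\gamma)} .
\]
For small $\gamma$ this contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Choose $\gamma\leq\min(\gamma_0,\frac12)$ with $1/\gamma$ an integer, and $r_0$ as in
Lemma \ref{lem:square}. Put $\gamma_j=\gamma^{2^j}$ and $r_{j+1}=\gamma_j^{-8}r_j$. By
induction, $g(R)\leq\gamma_j$ for $R\geq r_j$. Since
$r_{j+1}\leq r_0\gamma_j^{-16}$, we get $g(R)\leq(r_0/R)^{1/16}$ for
$r_j\leq R\leq r_{j+1}$.
\end{proof}

\section{Four disjoint clusters}\label{sec:four}

We now show that the conclusion of Proposition \ref{prop:poly} is impossible.

\begin{proposition}\label{prop:four}
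If $G$ is regular, then $R^{1/16}g(R)$ is unbounded.
\end{proposition}

For the rest of the section suppose, to the contrary, that $g(R)\leq CR^{-1/16}$.
Fix $\theta>0$ with $4\theta<3-2s$, and take $M,\tau_0$ from Proposition
\ref{prop:chain}. Given integers $r$ and $L=rM^n$, call a subsystem $D$
\emph{$\tau$-transparent} if $\op_D(\Lambda_{rM^j})\leq\tau$ for $0\leq j\leq n$. The
next lemma says that deleting one more cluster usually preserves transparency at
all scales at once.

\begin{lemma}\label{lem:keep}
There are $C_1\geq1$ and $\tau_1>0$ with the following property. Let
$0<\tau\leq\tau_1$, and let $r$ be large enough depending on $\tau$. If $D$ is
$\tau$-transparent and $A,A'$ are finite sets, then the clusters $S$ for which
$D\setminus S$ is $C_1\tau$-transparent carry at least half of the mass of
$\sum_{a\in A,x\in A'}W_D^{ax}$.
\end{lemma}

\begin{proof}
Fix $R=rM^j$ and put $\varepsilon=\tau/c_1$, where $\tau_1\leq c_1/2$. Let $h$ be the
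largest number such that $G_D(A,\cdot)\geq h$ on at least $\varepsilon|\Lambda_R|$
sites of $\Lambda_R$. Define $h'$ in the same way from $A'$. Apply Lemma
\ref{lem:spread} with both radii equal to $R$. It shows that the bounds
$G_D(A,\cdot)\geq c_1\varepsilon h$ and $G_D(A',\cdot)\geq c_1\varepsilon h'$ hold
together on at least half of $\Lambda_R$. Lemma \ref{lem:glue} then gives
\[
G_D(A,A')\geq c\,\varepsilon^2hh'/G_R .
\]
Let $Y$ be the set of sites of $\Lambda_R$ where $G_D(A,\cdot)\leq h$ and
$G_D(A',\cdot)\leq h'$. Then $|\Lambda_R\setminus Y|\leq2\varepsilon|\Lambda_R|$. The
function $f=\lambda\Sigma_R^{-1/2}\mathbf 1_Y$ is admissible for $\lambda=cR^{1/64}$,
and
\[
G_D(A,f)\,G_D(f,A')\leq C\lambda^2hh'/G_R\leq C\lambda^2\varepsilon^{-2}G_D(A,A').
\]
By \eqref{eq:exp}, the clusters with $(G_D-G_{D\setminus S})(Y,Y)>\tau\Sigma_R$ carry
at most a fraction $(1+C\lambda^2\varepsilon^{-2})e^{-\tau\lambda^2}$ of the mass. The
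sum of these fractions over all $j\geq0$ is less than $\frac12$ when $r$ is large.
The pairs in $\Lambda_R^2\setminus Y^2$ contribute at most $C\varepsilon$ to any
opacity. So all remaining clusters satisfy
$\op_{D\setminus S}(\Lambda_R)\leq2\tau+C\varepsilon\leq C_1\tau$ at every scale.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:four}]
Decrease $\tau_1$ so that $\op_D(\Lambda_r)\leq\tau_1$ forces $D$ to contain at least
half of the sites of $\Lambda_r$. At each such site $y$ we have
$G_D(\Lambda_r,y)\geq G_D(y,y)=1$. Fix $\tau$ with
$C_1^3\tau\leq\min(\tau_0,\tau_1)$. By Proposition \ref{prop:chain}, every
$C_1^3\tau$-transparent subsystem satisfies
\begin{equation}\label{eq:arm}
G_D(\Lambda_r,\Lambda_L)\geq L^{-\theta}\chi_L .
\end{equation}
Fix $r$ large enough for Lemma \ref{lem:keep} to apply with $\tau$, $C_1\tau$ and
$C_1^2\tau$. From now on constants may depend on $r$.

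Choose a box $\Lambda$ so large that it is $\tau$-transparent around every centre
$v\in\Lambda_L$, and write $Q_v=\Lambda_r(v)$. We choose four clusters one after
another, using \eqref{eq:arm} for each and Lemma \ref{lem:keep} for the first
three. By \eqref{eq:factor},
\begin{equation}\label{eq:fourarm}
\sum_{\substack{a_1,\dots,a_4\in Q_v\\x_1,\dots,x_4\in\Lambda_L(v)}}
\W_\Lambda^{a_1x_1\cdots a_4x_4}
\big[a_i\lr x_i\text{ for all $i$, in four distinct clusters}\big]
\geq\tfrac18L^{-4\theta}\chi_L^4 .
\end{equation}

Given $x_1,\dots,x_4$, let $\mathcal E_v$ be the event that
\begin{itemize}
\item all edges of $Q_v$ are open and every $x_i$ is connected to $Q_v$;
\item no two of the $x_i$ are connected once the edges of $Q_v$ are deleted.
\end{itemize}
For each $a_1,\dots,a_4$ in \eqref{eq:fourarm}, fix a set $P$ of edges of $Q_v$ whose
vertices of odd degree are $a_1,\dots,a_4$. Replace $n_1$ on the edges of $Q_v$ by
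arbitrary positive values, changing the parity exactly on $P$. The new pair of
currents has sources $x_1,\dots,x_4$ and belongs to $\mathcal E_v$. For fixed
$a_1,\dots,a_4$, the change of parities is injective. On each edge, the sum of the
weights with a given parity is at most $\cosh\beta_c$ before the change and at
least $\cosh\beta_c-1$ after it. There are at most $|Q_v|^4$ choices of the $a_i$.
Hence
\begin{equation}\label{eq:Ev}
\sum_{x_1,\dots,x_4\in\Lambda_{2L}}\W_\Lambda^{x_1x_2x_3x_4}[\mathcal E_v]
\geq cL^{-4\theta}\chi_L^4 .
\end{equation}

We count these branch points in the spirit of Burton and Keane \cite{BK}. Suppose
that $\mathcal E_v$ and $\mathcal E_{v'}$ both occur and that
$Q_v\cap Q_{v'}=\emptyset$. After the edges of $Q_v$ are deleted, the $x_i$ lie in
four distinct components, each of which meets $Q_v$. The box $Q_{v'}$ lies in a
single component, so at least three of these four avoid it. The edges of $Q_v$
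join those three without using $Q_{v'}$, which contradicts $\mathcal E_{v'}$. Thus
at most $|\Lambda_{2r}|$ of the events $\mathcal E_v$ occur together.

Sum \eqref{eq:Ev} over $v\in\Lambda_L$ and use the Gaussian inequality:
\[
cL^{3-4\theta}\chi_L^4\leq C\,\big\langle\sigma(\Lambda_{2L})^4\big\rangle
\leq CL^6\chi_L^2 .
\]
So $\chi_L^2\leq CL^{3+4\theta}$. But \eqref{eq:R} gives $\chi_L^2\geq cL^{6-2s}$, and
$6-2s>3+4\theta$. Letting $n\to\infty$ gives a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:decay}, \ref{thm:limit} and \ref{thm:coupling}}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
If $g(R)\to0$, then Propositions \ref{prop:poly} and \ref{prop:four} contradict
each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Summation by parts and the bound $G_R\leq C/R$ give $|F(\rho)|\leq C(1-\rho)$ for
$\rho$ near $1$. By Theorem \ref{thm:key}, $F$ is convex. So $F(\rho)/(1-\rho)$ is
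monotone and has a finite limit $A$ as $\rho\uparrow1$.

Take $b_L=1/L$, and let $\Gamma(x)dx$ be any subsequential limit of $\nu_L$. Then
$\Gamma(x)\leq C/|x|$. Taking $\rho=e^{-y/L^2}$ and using \eqref{eq:conv}, we find
$\int\Gamma\,\Delta^2e^{-y|x|^2}dx=Ay$. By Proposition \ref{prop:rigid}, all
subsequential limits agree, and $\nu_L\to A(24\pi|x|)^{-1}dx$. In particular
$A\geq0$.

Suppose that $A>0$. Then $G(0,\Lambda_{2L}\setminus\Lambda_L)\geq cL^2$ for large $L$.
Each term of this sum is at most $G_L$, so $c/L\leq G_L\leq C/L$. Hence $G$ is
regular, and Proposition \ref{prop:wick} gives $g(L)\to0$. This contradicts
Theorem \ref{thm:coupling}.

Therefore $A=0$, which means that $G(0,\Lambda_L)=o(L^2)$. Every term of this sum is
at least $G_{3L}$. So $G_L=o(1/L)$, and
$G(0,x)\leq G_{|x|_\infty}=o(1/|x|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
If $\eta=\frac12$ there is nothing to prove, so let $0\leq\eta<\frac12$. Since
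$G_{2L}/G_L\to2^{-1-\eta}$ and $G_L$ is monotone, \eqref{eq:R} holds for every
$s\in(1+\eta,\frac32)$. Theorem \ref{thm:coupling} gives $\limsup g(R)>0$. By
\eqref{eq:u} and \eqref{eq:reg}, the functions
$G_L^{-2}u(\lfloor Lx_1\rfloor,\dots,\lfloor Lx_4\rfloor)$ are dominated on bounded
sets by the integrable function $C|x_1-x_2|^{-s}|x_3-x_4|^{-s}$. If they tended to
zero almost everywhere, then so would $g(L)$. This proves (ii).

For (i), suppose that $\eta=0$ and take $b_L=G_L$. By dominated convergence,
$\nu_L\to\Gamma(x)dx$. The function $\Gamma$ is homogeneous of degree $-1$ and bounded
on the unit sphere. By scaling, $\int\Gamma\,\Delta^2e^{-y|x|^2}dx$ is proportional
to $y$. Proposition \ref{prop:rigid} shows that $\Gamma$ is a multiple of $|x|^{-1}$,
and Proposition \ref{prop:wick} gives $g(L)\to0$. This contradicts (ii), so
$\eta>0$.
\end{proof}

\end{document}
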